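\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Multiplicities and class numbers of $Q$-polynomial association schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the multiplicities of every $Q$-polynomial association scheme form a
log-concave sequence, which settles the unimodality conjecture of Bannai and Ito. We also
prove Stanton's conjecture on these multiplicities, and extend both results to
multivariate $Q$-polynomial schemes. The proofs use the triangular eigenvalue table of the
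entrywise powers of an idempotent. A $2$-adic argument with the same table shows that a
$Q$-polynomial scheme on $v$ points with $m_1\ge3$ has fewer than $4\log_2v$ classes and
fewer than $25m_1$ classes. Both bounds are optimal up to a constant factor.
\end{abstract}

\section{Introduction}\label{sec:intro}
Since the thesis of Delsarte \cite{De}, $P$-polynomial and $Q$-polynomial association
schemes have been studied as formal duals of each other. The former are the
distance-regular graphs, and their basic properties follow from counting paths. For
instance, the valencies of a distance-regular graph of diameter $d$ satisfy
$k_i^2\ge k_{i-1}k_{i+1}$, and $k_i\le k_j$ whenever $i\le j$ and $i+j\le d$
(see \cite{TL} and \cite[Chapters 4 and 5]{BCN}). A $Q$-polynomial scheme has no such
paths to count, and the dual statements have resisted proof.

In 1984 Bannai and Ito \cite{BI} conjectured that the multiplicities $m_0,m_1,\ldots,m_d$
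of a $Q$-polynomial scheme are unimodal. Stanton made the related conjecture that
$m_i\le m_{i+1}$ and $m_i\le m_{d-i}$ for $i<d/2$ (see \cite{CS}). Caughman and Sagan
\cite{CS} proved Stanton's inequalities for dual-thin schemes, and Pascasio \cite{Pa}
proved them for schemes which are also $P$-polynomial. To our knowledge both conjectures
have remained open in general.

There is a similar gap in the bounds on $d$. A distance-regular graph on $v$ vertices with
valency at least $3$ has $d\le5\log_2v$ by a theorem of Pyber \cite{Py}, and Godsil
\cite{Go} bounded $d$ by a linear function of any eigenvalue multiplicity greater than
$2$. On the dual side, Martin and Williford \cite{MW} proved that there are only finitely
many $Q$-polynomial schemes with a given $m_1\ge3$. Their proof uses a packing bound on
the sphere. We know of no earlier bound on $d$ that is polynomial in $m_1$ or logarithmic
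in $v$.

Our method resembles a device of Feng, Ge and Hu \cite{FGH}. To find the eigenmatrices of
a scheme on the Delsarte-Goethals code, they replace the relations by the powers of one
exponential sum and the restrictions of these powers to the Kerdock subcode. In the new
basis the character table is triangular. They use the table to construct a scheme. We
start from an arbitrary scheme with such a table and ask what its zeros force.

The zeros are used twice. First, they show that the leading terms of the powers give
orthogonal projections on tensor spaces, each proportional to a partial trace of the next.
Comparing their ranks proves both conjectures. The two rank inequalities involved are the
special cases for projections of the strong subadditivity and weak monotonicity of quantum
entropy, due to Lieb and Ruskai \cite{LR}; we give direct proofs. Secondly, the zeros
remove the initial terms of the Mahler expansion \cite{Ma} of $(-1)^z$. This makes a
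nonzero eigenvalue of a $\pm1$ matrix divisible by a large power of $2$, and the bounds on
$d$ follow.

Section~\ref{sec:prel} collects the definitions and the two results that we quote.
In Section~\ref{sec:main} we state the theorems and deduce them from two lemmas, which are
proved in Section~\ref{sec:completion}. Appendix A treats the Delsarte-Goethals scheme as
an example, and Appendix B contains a lemma from linear algebra.

\section{Preliminaries}\label{sec:prel}
\subsection{Association schemes}
Let $X$ be a set of $v$ points. A {\it $d$-class association scheme} on $X$, $d\ge1$, is
given by nonzero symmetric $0/1$ matrices $A_0=I,A_1,\ldots,A_d$ indexed by $X$, whose sum
is the all-one matrix $J$ and whose real span $\A$ is closed under matrix multiplication.
The {\it Bose-Mesner algebra} $\A$ is also closed under the entrywise product $\circ$. It
has a basis of $d+1$ primitive idempotents, one of which is $E_0=J/v$. They are orthogonal
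projections onto mutually orthogonal subspaces, and their ranks are the
{\it multiplicities}. An idempotent of rank $m$ has all diagonal entries equal to $m/v$.

The entries of the idempotents generate the {\it splitting field}, and the scheme is
{\it rational} if this field is $\QQ$. For symmetric matrices $A,B,C$ we have
\begin{equation}\label{eq:triple}
\tr\big((A\circ B)C\big)=\tr\big(A(B\circ C)\big),
\end{equation}
since both sides are the sum of the entries of $A\circ B\circ C$. General references are
\cite{BI,BCN}.

\subsection{$Q$-polynomial schemes}
An ordering $E_0,E_1,\ldots,E_d$ of the primitive idempotents is {\it $Q$-polynomial} if,
for each $j<d$, the matrix $E_1\circ E_j$ is a linear combination of $E_0,\ldots,E_{j+1}$
in which $E_{j+1}$ has a nonzero coefficient. A $Q$-polynomial scheme is a scheme with
such an ordering, and we write $m_j$ for the rank of $E_j$. The next two results are
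needed only to bound $d$ for schemes which are not rational.

\begin{lemma}[Martin and Williford \cite{MW}]\label{lem:MW}
The splitting field of a $Q$-polynomial scheme with $m_1\ge3$ has degree at most $2$
over $\QQ$.
\end{lemma}

\begin{lemma}[Suzuki \cite{Su}]\label{lem:Su}
Let $E_0,\ldots,E_d$ be a $Q$-polynomial ordering with $m_1\ge3$ and $d\ge6$. Any other
$Q$-polynomial ordering of the scheme is one of
\begin{enumerate}[(I)]
\item $E_0,E_2,E_4,\ldots,E_3,E_1$;
\item $E_0,E_d,E_1,E_{d-1},E_2,\ldots$;
\item $E_0,E_d,E_2,E_{d-2},E_4,\ldots,E_{d-1},E_1$;
\item $E_0,E_{d-1},E_2,E_{d-3},E_4,\ldots,E_1,E_d$.
\end{enumerate}
\end{lemma}

The table in \cite{FGH} is built from two functions, so we shall allow several variables,
following Bannai, Kurihara, Zhao and Zhu \cite{BKZZ}. Write $\NN=\{0,1,\ldots\}$. Let
$\preceq$ be a monomial order on $\NN^\ell$, that is, a total order which is invariant
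under translation and has least element $0$. Let $\D\subset\NN^\ell$ be a finite set
containing the unit vectors $\eps_1,\ldots,\eps_\ell$, such that $\alpha+\beta\in\D$ with
$\alpha,\beta\in\NN^\ell$ implies $\alpha\in\D$.

A scheme is {\it $Q$-polynomial on $\D$} if its primitive idempotents are labelled
$E_\alpha$, $\alpha\in\D$, with $E_0=J/v$, so that the following holds for all $i$ and
$\alpha$. The matrix $E_{\eps_i}\circ E_\alpha$ is a linear combination of the $E_\eta$
with $\eta\preceq\alpha+\eps_i$, and if $\alpha+\eps_i\in\D$ then the coefficient of
$E_{\alpha+\eps_i}$ is nonzero. We write $m_\alpha$ for the rank of $E_\alpha$. The case
$\ell=1$, $\D=\{0,\ldots,d\}$ is the previous definition.

\subsection{Partial traces}
All spaces are finite-dimensional real Euclidean spaces. The {\it partial trace} $\tr_W$
is the linear map from operators on $V\otimes W$ to operators on $V$ given by
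$\tr_W(B\otimes C)=\tr(C)B$. It is defined in the same way when $W$ is the first factor.
It preserves the trace. For operators $B$ on $V$, $F$ on $U\otimes V$ and $G$ on
$V\otimes W$, we have
\begin{align}
\tr\big(G(B\otimes I_W)\big)&=\tr\big((\tr_WG)B\big),\label{eq:pt1}\\
\tr\big((F\otimes I_W)(I_U\otimes G)\big)&=\tr\big((\tr_UF)(\tr_WG)\big).\label{eq:pt2}
\end{align}
Both identities are immediate when $F$ and $G$ are tensor products, and extend by
linearity.

\section{Inequalities for $Q$-polynomial schemes}\label{sec:main}
We begin with the conjecture of Bannai and Ito, in a stronger form.

\begin{theorem}\label{thm:BI}
The multiplicities of a $d$-class $Q$-polynomial scheme satisfy
\[
m_i^2\ge m_{i-1}m_{i+1}\qquad(0<i<d),
\]
with equality only if $m_{i-1}=m_i=m_{i+1}$. In particular, they are unimodal.
\end{theorem}

Stanton's conjecture consists of the cases $j=i+1$ and $j=d-i$ of the next theorem.

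\begin{theorem}\label{thm:St}
In a $d$-class $Q$-polynomial scheme, $m_i\le m_j$ whenever $0\le i\le j$ and $i+j\le d$.
\end{theorem}

Both will be read off from Theorem~\ref{thm:main}, for which we need some notation.
Consider a scheme which is $Q$-polynomial on $\D$. Put
\[
S_i=\frac{v}{m_{\eps_i}}E_{\eps_i},\qquad
N_\beta=S_1^{\circ\beta_1}\circ\cdots\circ S_\ell^{\circ\beta_\ell}
\quad(\beta\in\NN^\ell),
\]
where the powers are entrywise and $N_0=J$. These matrices take the place of the power
sums in \cite{FGH}. They are positive semidefinite by the Schur product theorem, and
$N_\alpha\circ N_\beta=N_{\alpha+\beta}$.

\begin{lemma}\label{lem:table}
Let $\delta\in\D$ and $\beta\in\NN^\ell$. Then $N_\beta\circ E_\delta$ is a linear
combination of the $E_\eta$ with $\eta\preceq\delta+\beta$, and if $\delta+\beta\in\D$
then the coefficient of $E_{\delta+\beta}$ is nonzero. In particular, for $\alpha\in\D$
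there is a number $\lambda_\alpha>0$ such that
\begin{equation}\label{eq:table}
N_\alpha E_\alpha=\lambda_\alpha E_\alpha,\qquad
N_\alpha E_\eta=0\quad\text{for }\eta\succ\alpha.
\end{equation}
\end{lemma}
\begin{proof}
The first assertion is trivial for $\beta=0$. Suppose that it holds for $\beta$, and
multiply entrywise by $S_i$. A term $E_\eta$ gives terms $E_{\eta'}$ with
\[
\eta'\preceq\eta+\eps_i\preceq\delta+\beta+\eps_i,
\]
and equality throughout requires $\eta=\delta+\beta$. If $\delta+\beta+\eps_i\in\D$, then
$\delta+\beta\in\D$, and the leading coefficient is a product of two nonzero numbers. This
completes the induction. Taking $\delta=0$ gives (\ref{eq:table}).
\end{proof}

For $\alpha\in\D$, a {\it family of type $\alpha$} is a family $a=(a_x)_{x\in X}$ of
vectors in a Euclidean space whose Gram matrix is $N_\alpha$. Such families exist because
$N_\alpha$ is positive semidefinite. To each of them we attach the operator
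\[
\Pi(a)=\frac1{\lambda_\alpha}\sum_{x,y\in X}(E_\alpha)_{xy}\,a_xa_y^\top .
\]
If $a$ and $b$ have types $\alpha$ and $\beta$, and $\alpha+\beta\in\D$, then
$a\otimes b=(a_x\otimes b_x)_{x\in X}$ has type $\alpha+\beta$.

\begin{theorem}\label{thm:main}
Let a scheme be $Q$-polynomial on $\D$, and let $\alpha,\beta,\gamma\in\NN^\ell$ satisfy
$\alpha+\beta+\gamma\in\D$. Then
\begin{enumerate}[(a)]
\item $m_{\alpha+\beta}\,m_{\alpha+\gamma}\ge m_\alpha\,m_{\alpha+\beta+\gamma}$;
\item $m_{\alpha+\beta}\,m_{\alpha+\gamma}\ge m_\beta\,m_\gamma$.
\end{enumerate}
If $\beta=\gamma$ and equality holds in (a), then
$m_\alpha=m_{\alpha+\beta}=m_{\alpha+2\beta}$.
\end{theorem}
\begin{proof}
Choose families $b,a,c$ of types $\beta,\alpha,\gamma$ in spaces $U,V,W$ respectively. We
rely on Lemma~\ref{lem:partial}, which is proved in the next section. It says that
$\Pi(a)$ is an orthogonal projection of rank $m_\alpha$, that
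\begin{equation}\label{eq:key}
\tr_W\Pi(a\otimes c)=\frac{m_{\alpha+\gamma}}{m_\alpha}\,\Pi(a),
\end{equation}
and that the same holds for any two families whose types have their sum in $\D$, with the
tensor factors in either order.

On $U\otimes V\otimes W$ consider the orthogonal projections
\[
F=\Pi(b\otimes a)\otimes I_W,\qquad
G=I_U\otimes\Pi(a\otimes c),\qquad
H=\Pi(b\otimes a\otimes c).
\]
By (\ref{eq:pt1}), and by (\ref{eq:key}) applied to $b\otimes a$ and $c$,
\[
\tr(HF)=\frac{m_{\alpha+\beta+\gamma}}{m_{\alpha+\beta}}\tr\Pi(b\otimes a)
=m_{\alpha+\beta+\gamma}=\tr H.
\]
For orthogonal projections $P,P'$, the number $\tr(PP')$ is the squared Frobenius norm of
$PP'$. Hence $(I-F)H=0$, so the image of $H$ lies in the image of $F$. In the same way it
lies in the image of $G$. Therefore $F-H$ and $G-H$ are orthogonal projections.

(a) By (\ref{eq:pt2}) and (\ref{eq:key}),
\[
\tr(FG)=\frac{m_{\alpha+\beta}}{m_\alpha}\cdot\frac{m_{\alpha+\gamma}}{m_\alpha}
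\,\tr\Pi(a)=\frac{m_{\alpha+\beta}\,m_{\alpha+\gamma}}{m_\alpha}.
\]
It follows that
\begin{equation}\label{eq:defect}
\frac{m_{\alpha+\beta}\,m_{\alpha+\gamma}}{m_\alpha}-m_{\alpha+\beta+\gamma}
=\tr\big((F-H)(G-H)\big)\ge0.
\end{equation}

(b) Taking partial traces over the middle space gives
\[
\tr_V\Pi(b\otimes a)=\frac{m_{\alpha+\beta}}{m_\beta}\,\Pi(b),\qquad
\tr_V\Pi(a\otimes c)=\frac{m_{\alpha+\gamma}}{m_\gamma}\,\Pi(c).
\]
These operators have norms $m_{\alpha+\beta}/m_\beta$ and $m_{\alpha+\gamma}/m_\gamma$.
Since $H\ne0$, the images of $F$ and $G$ share a nonzero vector. By Lemma~\ref{lem:CS} in
Appendix B, the product of the two norms is at least $1$.

Finally, suppose that $\beta=\gamma$ and that equality holds in (a). Take $W=U$ and $c=b$,
and let $\tau$ exchange the first and third tensor factors. The definition of $\Pi$ shows
that $G=\tau F\tau$ and $\tau H=H\tau=H$. By (\ref{eq:defect}) we have $(F-H)(G-H)=0$,
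and so
\[
(F-H)\tau(F-H)=0.
\]
Taking the trace gives $\tr(F\tau)=\tr H=m_{\alpha+2\beta}$. On the other hand,
$\tr((B\otimes C\otimes I_U)\tau)=\tr(B)\tr(C)$ for all operators $B$ on $U$ and $C$ on
$V$. Hence $\tr(F\tau)=\tr\Pi(b\otimes a)=m_{\alpha+\beta}$. Thus
$m_{\alpha+\beta}=m_{\alpha+2\beta}$, and equality in (a) then gives
$m_\alpha=m_{\alpha+\beta}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:BI} and \ref{thm:St}]
Take $\D=\{0,\ldots,d\}$. Theorem~\ref{thm:main}(a) with $\alpha=i-1$ and
$\beta=\gamma=1$ is the inequality of Theorem~\ref{thm:BI}, and the equality case carries
over. The ratios $m_{i+1}/m_i$ are therefore nonincreasing, so the sequence is unimodal.

For Theorem~\ref{thm:St}, take $\alpha=j-i$ and $\beta=\gamma=i$. Then
$\alpha+\beta+\gamma=i+j\le d$, and Theorem~\ref{thm:main}(b) gives $m_j^2\ge m_i^2$.
\end{proof}

We now turn to the number of classes, and from here on in this section $\ell=1$. The
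{\it degree} of a nonzero matrix $B\in\A$ is the largest $j$ such that $BE_j\ne0$.

\begin{theorem}\label{thm:classes}
Consider a $d$-class $Q$-polynomial scheme on $v$ points.
\begin{enumerate}[(a)]
\item If the scheme is rational, then $d\le2\lfloor\log_2v\rfloor-1$.
\item If $m_1\ge3$, then $d\le4\lfloor\log_2v\rfloor-1$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:adic} in the next section, if $\A$ contains a matrix of degree $r\ge1$
with rational entries, then $d+1\le2r\lfloor\log_2v\rfloor$. The matrix $E_1$ gives (a).

In (b) we have $v\ge1+m_1\ge4$, so the bound holds when $d\le7$. We may therefore assume
that $d\ge8$ and that the scheme is not rational. By Lemma~\ref{lem:MW} the splitting
field is quadratic. Let $\sigma$ be its nontrivial automorphism, acting entrywise on
matrices. It fixes each $A_i$ and respects both products. Hence it permutes the primitive
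idempotents, and $E_0^\sigma,\ldots,E_d^\sigma$ is a $Q$-polynomial ordering. This
ordering differs from the given one, because the entries of the idempotents generate the
field.

We apply Lemma~\ref{lem:Su}. In case (I) we have $E_1^\sigma=E_2$, and in case (II) we
have $E_2^\sigma=E_1$. Since $\sigma^2=1$, the matrix $E_1+E_2$ is fixed by $\sigma$ in
both cases. In cases (III) and (IV), the matrix $E_2$ is fixed. So $\A$ always contains a
matrix of degree $2$ with rational entries, and (b) follows.
\end{proof}

\begin{corollary}\label{cor:m1}
A $d$-class $Q$-polynomial scheme on $v$ points with $m_1\ge3$ satisfies $d<25m_1$ and
$v<71^{m_1}$. If it is rational, then $d<10m_1$ and $v<30^{m_1}$.
\end{corollary}
\begin{proof}
Write $m=m_1$ and $c=d/m$. The matrix $N_1$ is the Gram matrix of vectors $u_x\in\RR^m$,
so $N_j$ is the Gram matrix of the symmetric tensors $u_x^{\otimes j}$. By
(\ref{eq:table}) we have $m_j\le\operatorname{rank}N_j\le\binom{m+j-1}{j}$. Summing over
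$j$ gives
\[
v\le\binom{m+d}{m}\le\big(e(1+c)\big)^m,
\]
where $e$ is Euler's number. By Theorem~\ref{thm:classes}(b) we have $2^{d/4}<v$, and
hence $2^{c/4}<e(1+c)$. The function $2^{c/4}/(1+c)$ is increasing for $c\ge5$, and
$2^{25/4}>76>26e$. So $c<25$ and $v<(26e)^m<71^m$.

In the rational case we get $2^{c/2}<e(1+c)$. Since $2^5>11e$, the same reasoning gives
$c<10$ and $v<(11e)^m<30^m$.
\end{proof}

\noindent{\bf Remark:} The binary Hamming scheme of length $d$ is rational and has
$v=2^d$ and $m_1=d$. So the bounds on $d$ in Theorem~\ref{thm:classes} and
Corollary~\ref{cor:m1} have the correct order. The polygons have $m_1=2$ and
$d=\lfloor v/2\rfloor$, so the hypothesis $m_1\ge3$ cannot be dropped. The hexagon attains
equality in Theorem~\ref{thm:classes}(a).

\section{Completion of the proofs}\label{sec:completion}
\subsection{Partial traces of the operators $\Pi(a)$}
In this subsection the scheme is $Q$-polynomial on $\D$.

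\begin{lemma}\label{lem:partial}
Let $a$ be a family of type $\alpha$ in $V$. Then $\Pi(a)$ is an orthogonal projection of
rank $m_\alpha$. If $c$ is a family of type $\gamma$ in $W$ and $\alpha+\gamma\in\D$, then
\[
\tr_W\Pi(a\otimes c)=\tr_W\Pi(c\otimes a)=\frac{m_{\alpha+\gamma}}{m_\alpha}\,\Pi(a).
\]
\end{lemma}
\begin{proof}
Let $T$ be the matrix with columns $a_x$. Then $T^\top T=N_\alpha$ and
$\Pi(a)=\lambda_\alpha^{-1}TE_\alpha T^\top$. This operator is symmetric, and
(\ref{eq:table}) gives
\[
\Pi(a)^2=\lambda_\alpha^{-2}\,TE_\alpha N_\alpha E_\alpha T^\top=\Pi(a),\qquad
\tr\Pi(a)=\lambda_\alpha^{-1}\tr(E_\alpha N_\alpha)=m_\alpha .
\]
This proves the first assertion.

Since $\tr(c_xc_y^\top)=(N_\gamma)_{xy}$, both partial traces in the statement equal
\begin{equation}\label{eq:reduced}
\lambda_{\alpha+\gamma}^{-1}\,T\,(E_{\alpha+\gamma}\circ N_\gamma)\,T^\top .
\end{equation}
Write $E_{\alpha+\gamma}\circ N_\gamma=\sum_{\delta\in\D}t_\delta E_\delta$. We claim that
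only the term $\delta=\alpha$ contributes to (\ref{eq:reduced}).

First suppose that $\delta\prec\alpha$. By (\ref{eq:triple}),
\[
t_\delta m_\delta=\tr\big((E_{\alpha+\gamma}\circ N_\gamma)E_\delta\big)
=\tr\big(E_{\alpha+\gamma}(N_\gamma\circ E_\delta)\big).
\]
By Lemma~\ref{lem:table}, the matrix $N_\gamma\circ E_\delta$ involves only idempotents
$E_\eta$ with $\eta\preceq\delta+\gamma\prec\alpha+\gamma$. Hence $t_\delta=0$.

Next suppose that $\delta\succ\alpha$. Then
$(TE_\delta)^\top(TE_\delta)=E_\delta N_\alpha E_\delta=0$ by (\ref{eq:table}), so
$TE_\delta=0$.

Thus (\ref{eq:reduced}) is a scalar multiple of $\Pi(a)$. Its trace is
$\tr\Pi(a\otimes c)=m_{\alpha+\gamma}$, so the scalar is $m_{\alpha+\gamma}/m_\alpha$.
\end{proof}

\subsection{A $2$-adic estimate}
Here $\ell=1$. By (\ref{eq:table}), the matrices $N_0,\ldots,N_j$ form a basis of the span
of $E_0,\ldots,E_j$ for each $j\le d$. So a matrix in $\A$ has degree $j$ exactly when it
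is obtained by applying a polynomial of degree $j$ entrywise to $N_1$, where $j\le d$.
Consequently, for nonzero $B,C\in\A$, the product $B\circ C$ is zero or has degree at most
$\deg B+\deg C$, and
\begin{equation}\label{eq:deg}
\deg(B\circ C)=\deg B+\deg C\qquad\text{if }\deg B+\deg C\le d.
\end{equation}

\begin{lemma}\label{lem:adic}
Suppose that the Bose-Mesner algebra of a $d$-class $Q$-polynomial scheme on $v$ points
contains a matrix $B$ of degree $r\ge1$ with rational entries. Then
$d+1\le2r\lfloor\log_2v\rfloor$.
\end{lemma}
\begin{proof}
The entries of $B$ are not all equal. Subtract the least entry from every entry, and scale
the result so that its entries are nonnegative integers with greatest common divisor $1$.
We obtain a matrix $Z\in\A$ of degree $r$ which has a zero entry and an odd entry. Define
$M\in\A$ by
\[
M_{xy}=(-1)^{Z_{xy}},
\]
and let $D$ be its degree. Since $M$ is not a multiple of $J$, we have $D\ge1$. Since
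$M\circ M=J$ has degree $0$, it follows from (\ref{eq:deg}) that
\begin{equation}\label{eq:half}
2D\ge d+1.
\end{equation}

For $k\ge0$, let $Z_k\in\A$ be the integer matrix with entries $\binom{Z_{xy}}{k}$. It is
an entrywise polynomial of degree $k$ in $Z$, so $Z_kE_D=0$ whenever $rk<D$. The binomial
expansion of $(1-2)^z$ gives
\[
M=\sum_{k\ge0}(-2)^kZ_k,
\]
a sum with finitely many nonzero terms. Put $t=\lceil D/r\rceil$. The terms with $k<t$
vanish on $E_D$, and the remaining terms add up to $2^tM'$ for an integer matrix
$M'\in\A$. Write $ME_D=\theta E_D$ and $M'E_D=\theta'E_D$. Then $\theta=2^t\theta'$, and
$\theta\ne0$ by the definition of $D$.

So $\theta'$ is a nonzero algebraic integer, and one of its conjugates has absolute value
at least $1$. The corresponding conjugate of $\theta$ has absolute value at least $2^t$.
It is again an eigenvalue of $M$, because $M$ has integer entries. The entries of $M$ are
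$\pm1$, so every eigenvalue has absolute value at most $v$. Hence $2^t\le v$ and
\[
D\le rt\le r\lfloor\log_2v\rfloor .
\]
Together with (\ref{eq:half}) this proves the lemma.
\end{proof}

\section{Conclusion}
We have shown that the multiplicities of a $Q$-polynomial scheme are log-concave and
satisfy Stanton's inequalities, as the valencies of a distance-regular graph do. When
$m_1\ge3$, the number of classes is $O(\log v)$ and $O(m_1)$. The last bound makes the
finiteness theorem of Martin and Williford effective with the correct order of growth.

Two questions are left open. We have not determined the best constants in
Theorem~\ref{thm:classes} and Corollary~\ref{cor:m1}; it would be interesting to know
whether the binary Hamming schemes are asymptotically extremal. Also, polygons with at
least seven vertices give equality in Theorem~\ref{thm:BI}, and we have not decided
whether any other scheme does.

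\section*{Appendix A}
We check that Theorem~\ref{thm:main} applies to the $9$-class scheme of \cite{FGH} on the
quaternary Delsarte-Goethals code of length $q$. In that paper the eigenspaces are indexed
by sets of characters $\E_0,\ldots,\E_9$. The element $\mathcal N_{2i+j}$ is given by the
function $S^iK^j$, $0\le i\le4$, $0\le j\le1$, where $S$ is the exponential sum attached
to a codeword and $K$ is the indicator of the Kerdock subcode.

Label the idempotent of $\E_{2i+j}$ by $(i,j)$, and order $\NN^2$ lexicographically. The
character table $\mathfrak T$ of \cite{FGH} is upper triangular with nonzero diagonal.
Hence the first $k$ idempotents and the first $k$ of the functions $S^iK^j$ span the same
space, for each $k$. The table also shows that $S$ is a multiple of $E_{(1,0)}$ and that
$K$ is a multiple of $E_{(0,0)}+E_{(0,1)}$. Since $K^2=K$, the scheme is $Q$-polynomial on
$\{0,\ldots,4\}\times\{0,1\}$. With $n=2q$, its multiplicities $m_{(i,j)}$ are as follows
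\cite[Appendix A]{FGH}.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|ccccc}
 & i=0 & i=1 & i=2 & i=3 & i=4\\ \hline
j=0 & 1 & n & \frac{n(n-1)}2 & \frac{n(n-1)(n-2)}6 & \frac{(n-1)(n-2)}6\\
j=1 & \frac{n-2}2 & \frac{n(n-2)}2 & \frac{n(n-1)(n-2)}4 & \frac{n(n^2-4)}{12}
 & \frac{n^2-4}{12}
\end{array}
\]
Both parts of Theorem~\ref{thm:main} are attained here. The identity
$m_{(2,0)}m_{(0,1)}=m_{(2,1)}$ is equality in (a) for $\alpha=0$, $\beta=(2,0)$,
$\gamma=(0,1)$. The identity $m_{(1,0)}m_{(4,j)}=m_{(3,j)}$ is equality in (b) for
$\alpha=(1,0)$, $\beta=0$, $\gamma=(3,j)$.

\section*{Appendix B}
\renewcommand{\thesection}{B}
\setcounter{lemma}{0}
The following lemma is close to the operator form of weak monotonicity found by Lin, Kim
and Hsieh \cite{LKH}. We write $\|\cdot\|$ for the operator norm.

\begin{lemma}\label{lem:CS}
Let $P$ and $P'$ be orthogonal projections on $U\otimes V$ and $V\otimes W$ respectively.
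If the images of $P\otimes I_W$ and $I_U\otimes P'$ share a nonzero vector, then
$\|\tr_VP\|\,\|\tr_VP'\|\ge1$.
\end{lemma}
\begin{proof}
Let $(f_s)$ and $(g_t)$ be orthonormal bases of the images of $P$ and $P'$. In orthonormal
coordinates, regard $f_s$ as a $\dim U\times\dim V$ matrix $F_s$, and $g_t$ as a
$\dim V\times\dim W$ matrix $G_t$. Then
\[
\tr_VP=\sum_sF_sF_s^\top,\qquad \tr_VP'=\sum_tG_t^\top G_t .
\]
A unit vector $w$ in both images can be written as
\[
w=\sum_sf_s\otimes z_s=\sum_ty_t\otimes g_t,
\]
where $z_s\in W$, $y_t\in U$ and $\sum_s|z_s|^2=\sum_t|y_t|^2=1$. Take the inner product
of the two expressions and apply the Cauchy-Schwarz inequality:
\[
1=\sum_{s,t}\langle F_s^\top y_t,\,G_tz_s\rangle
\le\Big(\sum_{s,t}|F_s^\top y_t|^2\Big)^{1/2}\Big(\sum_{s,t}|G_tz_s|^2\Big)^{1/2}.
\]
The first sum on the right equals $\sum_ty_t^\top(\tr_VP)y_t$, which is at most
$\|\tr_VP\|$. Likewise the second is at most $\|\tr_VP'\|$.
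\end{proof}

\end{document}
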